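\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\df}{\operatorname{def}}

\title{Edge Coloring of Interval Graphs: Only Neighborhoods Matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The chromatic index of a graph of maximum degree $\Delta$ is either $\Delta$ or $\Delta+1$. The complexity of deciding between the two on interval graphs is an open entry in Johnson's table of 1985. We show that the problem can be solved in linear time. The algorithm rests on a characterization: for all sufficiently large $\Delta$, an interval graph needs $\Delta+1$ colors if and only if the closed neighborhood of some vertex is overfull. This confirms, for interval graphs of large degree, a conjecture of de Figueiredo, Meidanis, and de Mello. The proof partitions the vertices of high degree into near-cliques arranged along the line, and reduces the coloring problem to a parity problem on the thin cuts between them.
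\end{abstract}

\section{Introduction}

An \emph{interval graph} is the intersection graph of a finite family of intervals on the real line. An \emph{edge coloring} gives different colors to edges with a common end, and the \emph{chromatic index} $\chi'(G)$ is the smallest number of colors in an edge coloring of $G$. Vizing~\cite{vizing} proved that $\chi'(G)$ is $\Delta$ or $\Delta+1$, where $\Delta$ is the maximum degree. Holyer~\cite{holyer} proved that deciding whether it is $\Delta$ is NP-complete.

Johnson~\cite{johnson} listed the restriction to interval graphs as open in 1985, and it was still open when his table was revised~\cite{revising}. As far as we know, it has remained open even for unit interval graphs. We settle it as follows.

\begin{theorem}\label{thm:main}
The chromatic index of an interval graph with $n$ vertices and $m$ edges can be computed in $O(n+m)$ time.
\end{theorem}

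There is a simple reason for a graph to need $\Delta+1$ colors. Suppose that $\Delta$ is even and $z$ has degree $\Delta$. A color appears on at most $\Delta/2$ edges inside the closed neighborhood $N[z]$. Hence $\Delta$ colors do not suffice when $N[z]$ contains fewer than $\Delta/2$ nonadjacent pairs, and in this case $N[z]$ is an \emph{overfull neighborhood}. De Figueiredo, Meidanis, and de Mello~\cite{local} conjectured that chordal graphs, which include interval graphs, have no other obstruction. Graphs of bounded degree can be handled by dynamic programming, so the following suffices for Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:structure}
There is a constant $\Delta_0$ such that an interval graph of maximum degree $\Delta\ge\Delta_0$ has chromatic index $\Delta+1$ if and only if it has an overfull neighborhood.
\end{theorem}

The case of odd $\Delta$ is known~\cite{dually,bojarshinov}. For even $\Delta$, earlier results concern special shapes: graphs with a universal vertex~\cite{plantholt}, and unit interval graphs that have at most three maximal cliques~\cite{indifference}, are split~\cite{ortiz}, or have no twins~\cite{reduced}. There are also strong results on dense graphs, such as the proof of the 1-factorization conjecture for large graphs~\cite{csaba}. They need $\Delta$ to be linear in $n$, whereas an interval graph can be arbitrarily long.

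Our starting point is an idea from the kernelization algorithm of Ke, Cao, Ouyang, and Wang~\cite{ke}. Instead of using the overlapping cliques of a clique path, they \emph{partition} a unit interval graph into cliques, one for each of a sequence of points, so that each clique interacts only with the nearby ones. (The bubble model of Heggernes, Meister, and Papadopoulos~\cite{bubble} is a related structure.) Disjointness is valuable for edge coloring because the edges inside different parts can be colored last, and independently. We adapt the partition to the vertices of high degree in an arbitrary interval graph. Its parts, which we call \emph{cells}, are near-cliques of size $\Theta(\Delta)$. If the edges outside a cell are colored randomly enough, then the coloring extends to the cell whenever every color is missing at an even number of its vertices. Setting a random structure aside for such a final step is the absorbing method, as used for graph decompositions in, e.g., \cite{barber,keevash}. We carry it out with the list coloring theorem of Kahn~\cite{kahn} and a decomposition theorem of Keevash~\cite{keevash}.

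The second ingredient, where most of the work lies, is the control of these parities. They are easy to adjust between cells joined by many well-spread edges. But an interval graph can be a long chain of near-cliques joined by cuts of about $\Delta/2$ edges, and the colors on one cut then constrain those on the next. We color all such cuts in advance. A Kempe chain argument shows that either this succeeds or some vertex set spans too many edges, and the interval model turns such a set into an overfull neighborhood.

\paragraph{Organization.} Section~\ref{sec:cells} builds the cells. Section~\ref{sec:cuts} locates the thin cuts, and Section~\ref{sec:parity} colors them. Section~\ref{sec:coloring} completes the coloring. Section~\ref{sec:remarks} gives the algorithm.

\section{The cell partition}\label{sec:cells}

Throughout, $G$ is a simple interval graph of maximum degree $\Delta$. We fix a model by closed intervals $I(v)$ with distinct endpoints, and we often identify a vertex with its interval. Neighborhoods $N(v)$ and $N[v]$ always refer to $G$. For a point $p$, let $Q(p)$ be the clique of vertices containing $p$. We begin with the known argument for odd degree.

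\begin{proposition}[\cite{dually,bojarshinov}]\label{prop:odd}
If $\Delta$ is odd, then $\chi'(G)=\Delta$.
\end{proposition}
\begin{proof}
Label the vertices in decreasing order of right endpoints. When we reach $v$, all labeled vertices within distance two of $v$ belong to $N[w]$, where $w$ is the vertex of $N[v]$ that ends last. Thus $\Delta+1$ labels suffice to give distinct labels to vertices within distance two. Take a $\Delta$-edge-coloring of the complete graph on the labels, and give each edge of $G$ the color of the pair of labels on its ends.
\end{proof}

Until Section~\ref{sec:remarks}, we assume that $\Delta$ is even and that $G$ has no overfull neighborhood. For $v\in U\subseteq V(G)$, the \emph{deficiency} of $v$ in $U$ is $\df_U(v)=\Delta-|N(v)\cap U|$. Let $\df(U)=\sum_{v\in U}\df_U(v)$.

\begin{lemma}\label{lem:early}
Among the vertices of deficiency zero in $U$, let $z$ be the one that ends first. Let $S$ consist of the vertices of $U$ that end before $z$ ends.
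\begin{enumerate}
\item[(i)] If $v\in S$ is not adjacent to $z$, then $N(v)\cap U\subseteq S$.
\item[(ii)] If $S\subseteq N(z)$, then each $v\in S$ is nonadjacent to exactly $\df_U(v)$ other vertices of $N[z]$, and the left vertex of every nonadjacent pair in $N[z]$ is in $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $N[z]\subseteq U$ and $|N[z]|=\Delta+1$. In (i), a neighbor of $v$ in $U\setminus S$ would contain $I(z)$. Its closed neighborhood would contain both $N[z]$ and $v$, which is too many vertices. In (ii), each neighbor of $v$ in $U$ is in $S$ or contains the right endpoint of $z$, so it belongs to $N[z]$. Finally, the left vertex of a nonadjacent pair in $N[z]$ ends before the other one starts, hence before $z$ ends.
\end{proof}

\begin{corollary}\label{cor:def}
Every nonempty set $U\subseteq V(G)$ has $\df(U)\ge\Delta$.
\end{corollary}
\begin{proof}
Suppose that $\df(U)<\Delta$. Every $v\in U$ has a neighbor of deficiency zero, since otherwise $v$ and its neighbors in $U$ would contribute at least $\Delta$. So $z$ and $S$ exist as in Lemma~\ref{lem:early}, and $S\subseteq N(z)$ by (i). Define $z'$ and $S'$ in the same way in the mirror image of the model.

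For $v\in S$, let $r(v)$ count the vertices of $N[z]$ lying entirely to the right of $v$. For $v\in S'$, let $\ell(v)$ count the vertices of $N[z']$ lying entirely to its left. Neither neighborhood is overfull, so $\sum r(v)\ge\Delta/2$ and $\sum\ell(v)\ge\Delta/2$. By (ii), each of $r(v)$ and $\ell(v)$ is at most $\df_U(v)$. If $v\in S\cap S'$, then every vertex counted by $r(v)$ starts after $v$ ends and before $z$ ends. It therefore starts inside $I(z')$, and (ii) applied to $z'$ gives $r(v)+\ell(v)\le\df_U(v)$. Summing yields $\df(U)\ge\Delta$, a contradiction.
\end{proof}

We use small constants
\[
1/\Delta\ \ll\ \eta\ \ll\ \zeta\ \ll\ \kappa\ \ll\ 1,
\]
each chosen sufficiently small in terms of those to its right. The constants hidden by $O(\cdot)$ are absolute, and $o(\cdot)$ refers to $\Delta\to\infty$.

Suppose, for a contradiction, that $\chi'(G)>\Delta$. Let $H$ be an edge-minimal spanning subgraph with $\chi'(H)>\Delta$. Vizing's adjacency lemma~\cite{val} states that for every edge $uv$ of $H$, the vertex $u$ has at least $\Delta-d_H(v)+1$ neighbors of degree $\Delta$ in $H$.

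A point $p$ is \emph{deep} if $|Q(p)|\ge\Delta/20$, and a vertex is \emph{deep} if it contains a deep point. Let $G'$ consist of $H$ and all edges of $G$ between deep vertices. We will obtain the contradiction by coloring $G'$ with $\Delta$ colors. Call a vertex \emph{high} if its degree in $G'$ exceeds $(1-\eta)\Delta$.

\begin{proposition}
Every high vertex is deep.
\end{proposition}
\begin{proof}
Let $u$ not be deep. Fewer than $\Delta/10$ of its neighbors contain an endpoint of $I(u)$. The others lie inside $I(u)$, and all their edges belong to $G[N[u]]$. This is an interval graph with clique number less than $\Delta/20$, so it has fewer than $(\Delta+1)\Delta/20$ edges. Consequently $u$ has fewer than $\Delta/10+(\Delta+1)/5<\Delta/3$ neighbors of degree at least $\Delta/2$ in $G$. By the adjacency lemma, $u$ has no other neighbors in $H$. Its degree in $G'$ is thus less than $\Delta/3$.
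\end{proof}

\begin{lemma}\label{lem:cells}
There are disjoint sets of deep vertices, called \emph{cells}, that together contain every high vertex. Each cell has between $\Delta/101$ and $2\Delta$ vertices, and each of its vertices has at most $8\eta\Delta$ nonneighbors in it.
\end{lemma}
\begin{proof}
Let $x_1<x_2<\cdots$ be an inclusion-minimal set of deep points meeting every high interval. For each $j$, some high vertex $v_j$ contains $x_j$ and no other of these points. Call $x_j$ \emph{crowded} if $|Q(x_j)|\ge(1-2\eta)\Delta$.

Suppose that a vertex $w$ contains $x_{j-2},\ldots,x_{j+2}$. Then $N[v_{j-1}]$ and $N[v_{j+1}]$ are both contained in $N[w]$, so they share at least $(1-2\eta)\Delta$ vertices. All these contain $x_j$, which is therefore crowded. Hence an interval contains at most four of the points that are not crowded.

Keep all points that are not crowded, and a maximal set of crowded points whose cliques are pairwise disjoint. Every interval contains at most five kept points. By Hall's theorem, we can give each kept point $x$ its own $\lfloor\Delta/100\rfloor$ vertices of $Q(x)$. They start the cell of $x$.

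Each remaining high vertex contains some $x_j$. If $x_j$ is kept, put the vertex in its cell. Otherwise $Q(x_j)$ meets $Q(x)$ for a kept crowded point $x$, and we put the vertex in the cell of $x$. In the latter case the two cliques lie in one closed neighborhood, so they share at least $(1-4\eta)\Delta-1$ vertices. Thus every member of this cell outside $Q(x)$ has that many neighbors in $Q(x)$. Each vertex of $Q(x)$ has at most $2\eta\Delta+1$ neighbors outside $Q(x)$, so there are at most $3\eta\Delta$ such members. The stated bounds follow.
\end{proof}

Attach new leaves to each vertex of a cell until its degree in $G'$ becomes exactly $\Delta$, and call the result $G^+$. Distances are measured in $G\cup G^+$. A \emph{ball} always has its radius bounded by an absolute constant.

\begin{corollary}\label{cor:local}
Every cell has diameter at most two. Every ball contains $O(\Delta)$ vertices of $G$ and meets $O(1)$ cells.
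\end{corollary}
\begin{proof}
Any two vertices of a cell have a common neighbor in it. The intervals within distance $r-1$ of a vertex $v$ are covered by the intervals on two shortest paths from $v$. So at most $(2r-1)(\Delta+1)$ vertices of $G$ are within distance $r$ of $v$. The last claim follows because cells are disjoint, have size $\Omega(\Delta)$, and have diameter at most two.
\end{proof}

\section{The thin cuts}\label{sec:cuts}

The \emph{nodes} are the cells and one further set, the \emph{exterior}, which consists of all other vertices of $G^+$, including the new leaves. Put $\sigma=\lfloor\Delta^{0.9}\rfloor$ and $\tau=\Delta^{0.95}$. Given a vertex set $Z$, a \emph{channel} between two disjoint sets is a set of at least $3\Delta/2$ edges of $G^+-Z$ between them such that
\begin{itemize}
\item each vertex is on at most $\sigma$ of the edges, and
\item each of the edges has an end within distance two of one fixed vertex.
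\end{itemize}
The second condition is automatic between two nodes, since one of them is a cell.

Start with $Z=\emptyset$. While some pair of adjacent nodes has no channel and has not been treated, treat it as follows. Take a maximal set of edges of $G^+-Z$ between the two nodes with at most $\sigma$ edges at each vertex. Add to $Z$ the vertices that are on exactly $\sigma$ of these edges. This adds at most $3\Delta/\sigma$ vertices. By maximality, $G^+-Z$ from then on has fewer than $3\Delta/2$ edges between the two nodes, at most $\sigma$ at each vertex. Fix the final set $Z$.

Next, start with the partition into nodes. While two of its sets have a channel between them, record one such channel and merge the two sets. The final sets are the \emph{parts}. Let $X_0$ be the part containing the exterior, and call the other parts $X_1,\ldots,X_q$ \emph{closed}. An edge of $G^+$ between different parts is a \emph{boundary edge}. A vertex is \emph{heavy} if it is on more than $\tau$ boundary edges, and \emph{light} otherwise.

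\begin{proposition}\label{prop:sparse}
Every ball contains $O(\Delta^{0.1})$ vertices of $Z$ and meets $O(1)$ recorded channels. Every heavy vertex is in $Z$. Every cell meets $O(\Delta^{1.1})$ boundary edges, of which $O(\Delta)$ avoid $Z$.
\end{proposition}
\begin{proof}
Each pair of adjacent nodes includes a cell, and each cell is in $O(1)$ such pairs by Corollary~\ref{cor:local}. A pair contributes $O(\Delta^{0.1})$ vertices to $Z$, all in or next to its cell, and it contributes edges to at most one recorded channel. This proves the first claim. Adjacent nodes in different parts have no channel, so their pair was treated. Hence a vertex outside $Z$ is on $O(\sigma)$ boundary edges, and a cell meets $O(\Delta)$ boundary edges that avoid $Z$. The remaining claims follow.
\end{proof}

\begin{lemma}\label{lem:center}
For each closed part $X_i$ there is a point $p_i$ such that $Q_i=Q(p_i)$ has at least $\Delta-2\Delta^{0.6}$ vertices, all of them light and in $X_i$.
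\end{lemma}
\begin{proof}
In each cell, only $O(\Delta^{0.5})$ vertices are on more than $\Delta^{0.6}$ boundary edges. Among the other vertices of $X_i$, let $z$ end first, and let $p_i$ be its right endpoint. The vertex $z$ has at least $\Delta-\Delta^{0.6}$ neighbors in $X_i$. They lie in $O(1)$ cells, so all but $O(\Delta^{0.5})$ of them contain $p_i$. Thus $|Q_i\cap X_i|\ge\Delta-2\Delta^{0.6}$.

Every $v\in Q_i$ is deep, so $Q_i$ is a clique of $G'$ and $v$ is high. Only $O(\Delta^{0.6})$ edges at $v$ go outside $Q_i\cap X_i$. Since $v$ has $\Omega(\Delta)$ neighbors in its own cell, this cell meets $X_i$. Therefore $v\in X_i$, and $v$ is light.
\end{proof}

Number the closed parts so that $p_1<\cdots<p_q$, and put $p_0=-\infty$, $p_{q+1}=\infty$, and $X_{q+1}=X_0$. A closed part $X_i$ is connected in $G$ and disjoint from the other cliques $Q_j$. Its intervals therefore lie strictly between $p_{i-1}$ and $p_{i+1}$.

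We want to color in advance all boundary edges and all edges at heavy vertices. If a heavy vertex has at least $4\tau$ edges of $G^+$ to the light vertices of one part, we call these edges a \emph{bundle}. Only the set of colors on a bundle will matter at first. A \emph{link} is an edge that is not in a bundle and is either a boundary edge or an edge at a heavy vertex.

We define an auxiliary multigraph $J$. It has the vertices of $G^+$, and in addition one \emph{terminal} for each part, denoted by the name of the part. The word ``vertex'' will never refer to a terminal. The edges of $J$ are the links and the following \emph{spokes}.
\begin{itemize}
\item Each edge of a bundle gives a spoke from its heavy end to the part of its light end.
\item A heavy vertex of degree less than $\Delta$ in $G^+$ gets further spokes to $X_0$ until it has degree $\Delta$ in $J$.
\item A light vertex gets spokes to its own part until it has degree $\Delta$ in $J$.
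\end{itemize}
Every vertex has degree $\Delta$ in $J$, and only $O(\tau)$ of its edges are links. A light vertex of a closed part is \emph{free} if all its links, if any, go to new leaves.

\begin{lemma}\label{lem:plain}
Let $1\le i\le q$, and let $T$ be the set of vertices of $G$ that have a link to a light vertex of $X_i$. Then $T\cap Q_i=\emptyset$, and at least $0.8\Delta$ vertices of $Q_i$ have no neighbor in $T$. No vertex of $Q_i$ has links to vertices of $G$ on both sides of $p_i$.
\end{lemma}
\begin{proof}
No link joins two light vertices of $X_i$, so $T\cap Q_i=\emptyset$. Each $s\in T$ has at most $\Delta/20$ neighbors in $Q_i$. This is clear if $s$ is not deep. If it is deep, then all its edges to $Q_i$ are in $G'$. There are fewer than $4\tau$ of them, because $s$ is either heavy with no bundle to $X_i$, or light and outside $X_i$. The vertices on one side of $p_i$ have nested neighborhoods in $Q_i$. So at most $\Delta/10$ vertices of $Q_i$ have a neighbor in $T$.

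Suppose that $w\in Q_i$ has links to $s$ and $s'$ on opposite sides of $p_i$. If $z\in Q_i$ has no neighbor in $T$, then $I(z)\subseteq I(w)$, and $N[z]\subseteq N[w]\setminus\{s,s'\}$. Hence $z$ has at least two new leaves. Two such edges at each of these vertices outside $Z$ form a channel between $X_i$ and $X_0$, which is impossible.
\end{proof}

We now split $J$ into \emph{segments} $J_0,\ldots,J_q$. The segment $J_i$ receives the vertices lying strictly between $p_i$ and $p_{i+1}$ that are not free, the vertices of $Q_i$ with a link to the right of $p_i$, and the vertices of $Q_{i+1}$ with a link to the left of $p_{i+1}$. We divide the free vertices of $X_i$ between $J_{i-1}$ and $J_i$ so that the total numbers of their new leaves differ by at most $\tau$. Each new leaf goes with its neighbor, and each segment includes the edges at its vertices. By Lemma~\ref{lem:plain}, no link joins two segments. By the location of the parts, the spokes of $J_i$ go only to $X_i$, $X_{i+1}$, and $X_0$, which we call its terminals. Thus segments share nothing but terminals.

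\begin{lemma}\label{lem:cuts}
Let $1\le i\le q$.
\begin{enumerate}
\item[(i)] Every cut of $J$ that separates $X_i$ from $X_0$ has at least $\Delta$ edges.
\item[(ii)] In each of $J_{i-1}$ and $J_i$, every cut that separates $X_i$ from the other terminals has at least $\Delta/20$ edges.
\end{enumerate}
\end{lemma}
\begin{proof}
Most edges at a light vertex are spokes to its own part. We may therefore assume that each light vertex is on the same side of the cut as this terminal.

For (i), let $U$ be the set of vertices on the side of $X_i$. It is a nonempty subset of $V(G)$. An edge of a bundle leaves $U$ exactly when its spoke is in the cut. So the cut has $\sum_{v\in U}(\Delta-d_{G'[U]}(v))\ge\df(U)$ edges, and Corollary~\ref{cor:def} applies.

For (ii), consider by symmetry a cut of $J_{i-1}$ with $k<\Delta/20$ edges. Let $U$ consist of the light vertices of $X_i$, the heavy vertices of $J_{i-1}$ on the side of $X_i$, and all heavy vertices of $J_i$. Call a vertex of $U$ \emph{controlled} if it is free or belongs to $J_{i-1}$. Each unit of $\Delta-d_{G'[U]}(v)$ at a controlled vertex $v$ corresponds to an edge of the cut or to a new leaf of a free vertex of $X_i$ in $J_i$. There are at most $k+\tau$ such leaves, by the way we divided the free vertices. Hence the controlled vertices have total deficiency at most $2k+\tau<\Delta/8$ in $U$.

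Let $T$ be as in Lemma~\ref{lem:plain}. The vertices of $Q_i$ without neighbors in $T$ are free, so one of them, say $z^*$, has deficiency zero in $U$. Take $z$ and $S$ as in Lemma~\ref{lem:early}; then $z$ ends no later than $z^*$. An uncontrolled light vertex has a neighbor in $T$ to the right of $p_i$, so it ends after $z^*$. Every uncontrolled vertex of $S$ is therefore heavy, lies to the right of $p_i$, and is adjacent to $z^*$. There are $O(\Delta^{0.1})$ of these. All vertices of $S$ have positive deficiency, so $|S|<\Delta/7$.

Suppose that some $v\in S$ is not adjacent to $z$. By Lemma~\ref{lem:early}(i), it has deficiency more than $6\Delta/7$, and it is not adjacent to $z^*$. The second fact makes it controlled, which contradicts the first. So Lemma~\ref{lem:early}(ii) applies. Fewer than $\Delta/8$ nonadjacent pairs in $N[z]$ have a controlled left vertex. In any other nonadjacent pair, the left vertex is one of $O(\Delta^{0.1})$ vertices. The right vertex then starts between $p_i$ and the end of $z^*$, so it is one of the $O(\Delta^{0.6})$ vertices of $N(z^*)\setminus Q_i$. Thus $N[z]$ is overfull, a contradiction.
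\end{proof}

\section{The parities}\label{sec:parity}

A \emph{coloring} of $J$, or of a segment, assigns colors from $\{1,\ldots,\Delta\}$ to its edges so that each vertex sees every color once. There is no condition at terminals. Colorings exist: color the links greedily and give the remaining colors to the spokes. This section proves the following.

\begin{lemma}\label{lem:plan}
There is a coloring of $J$ in which every color appears an even number of times at each of $X_1,\ldots,X_q$.
\end{lemma}

In a colored segment, the \emph{parity} of a color at a terminal is the parity of the number of spokes of that color there. The even colors and the odd colors are the two \emph{classes} at the terminal. A recoloring \emph{shrinks} a class if it decreases by two the number of colors with that parity. A set of colors is \emph{large} if it has at least $\Delta/20$ elements. Since each vertex has $o(\Delta)$ links, all but $o(\Delta)$ colors are on spokes at all of any $O(1)$ given vertices.

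A \emph{chain} is a path of two alternating colors that starts and ends at terminals, possibly the same one, and has only vertices in between. It is \emph{short} if it has one or two vertices. Swapping the colors on a chain gives another coloring. If the ends are different, the swap flips the parities of both colors at both ends. Otherwise it changes no parity.

\begin{lemma}\label{lem:chain}
Let $F$ be a large class at a terminal $X$ of a colored segment. At least one of the following holds.
\begin{enumerate}
\item[(a)] The segment has a cut of size $\Delta-|F|$ that separates $X$ from the other terminals.
\item[(b)] After a recoloring that changes no parity, there is a short chain from $X$ to another terminal with both colors in $F$. If a partition of $F$ into two large sets is given, the chain has one color in each.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that some vertex has spokes with colors in $F$ both to $X$ and to another terminal. Two such spokes form a short chain. If a partition is given, then both its sets appear on spokes at this vertex, so the two spokes can be chosen with colors in different sets.

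Otherwise, let $Y$ be the set of vertices whose spokes with colors in $F$ all go to $X$. The other vertices have no such spoke to $X$. Consider the cut formed by the edges leaving $Y\cup\{X\}$. Let $e$ be an edge of the cut, and let $\beta\in F$ be on a spoke at each vertex of $e$. Then $e$ and these spokes form a short chain from $X$ to another terminal. In particular, if $e$ has a color in $F$, we obtain (b); when a partition is given, we take $\beta$ from the set not containing the color of $e$.

So assume that no color of $F$ is in the cut. The number of cut edges of any color is congruent modulo two to $|Y|$ plus its parity at $X$. Hence each color outside $F$ appears an odd number of times in the cut. If each appears once, we have (a). Otherwise take three cut edges of one color, and a color $\beta\in F$ that is on spokes at all their vertices. Two of the three resulting chains end at the same terminal. Swapping both changes no parity and puts $\beta$ on a cut edge. The other colors of $F$ have not moved, so this edge and a suitable one of them give (b), as before.
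\end{proof}

Call $X_i$ \emph{balanced} if $J_{i-1}$ and $J_i$ have equally many odd colors at $X_i$. It suffices to balance all closed terminals. Indeed, we can then permute the colors of $J_1,\ldots,J_q$ in turn so that the two sets of odd colors at each $X_i$ coincide. The difficulty is that a swap which helps at one end of a segment may do harm at the other. The next lemma follows this effect along the line.

\begin{lemma}\label{lem:prefix}
Let $1\le j\le q$. Let $J_0,\ldots,J_{j-1}$ be colored so that $X_1,\ldots,X_{j-1}$ are balanced, and let $F$ be a large class of $J_{j-1}$ at $X_j$. Suppose that no recoloring of these segments shrinks $F$ and keeps these terminals balanced. Then $\Delta-|F|\ge\Delta/20$, and $J_0\cup\cdots\cup J_{j-1}$ has a cut of size $\Delta-|F|$ that separates $X_j$ from $X_0$.
\end{lemma}
\begin{proof}
We use induction on $j$. Write $X=X_j$ and $X'=X_{j-1}$. If $J_{j-1}$ has a cut as in Lemma~\ref{lem:chain}(a), we are done by Lemma~\ref{lem:cuts}(ii). This must happen when $j=1$, since swapping a chain from (b) would shrink $F$. So assume that $j>1$ and that there is no such cut.

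Call a coloring of $J_{j-1}$ \emph{equivalent} if it has the same number of odd colors at $X$, and the same number at $X'$, as the given one. In any equivalent coloring, $F$ denotes the class at $X$ of the given parity. The hypothesis implies the following for every equivalent coloring.
\begin{quote}
$(*)$ A chain from $X$ to another terminal with both colors in $F$ ends at $X'$, and its two colors have the same parity at $X'$.
\end{quote}
Otherwise, swapping the chain would shrink $F$ without changing the number of odd colors at $X'$.

We claim that \emph{in every equivalent coloring, all colors of $F$ have the same parity at $X'$.} Suppose not. By Lemma~\ref{lem:chain}, we may assume that there is a short chain $P$ from $X$ to $X'$ with colors $\alpha,\beta\in F$. Choose it with only one vertex if possible. If $P$ has one vertex, let $e$ be its spoke to $X$. Otherwise let $e=uv$ be its link, with $u$ next to $X$. Name the colors so that $e$ has color $\alpha$. Let $\gamma\in F$ have the opposite parity to $\alpha$ and $\beta$ at $X'$.

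We first arrange that $e$ lies on an $\alpha\gamma$-chain with an end at $X$. This is automatic if $e$ is a spoke. If $e$ is a link, then by the choice of $P$, each vertex sends all or none of its spokes with colors in $F$ to $X$. So we are done if $\gamma$ is on a spoke at $u$. Suppose instead that $\gamma$ is on a link $uu'$. Choose $\delta\in F\setminus\{\beta\}$ that is on spokes at $u$, $v$, and $u'$. The $\alpha\delta$-chain through $uv$ goes from $X$ to another terminal, so by $(*)$ the colors $\alpha$ and $\delta$ have the same parity at $X'$. The $\gamma\delta$-chain through $uu'$ starts at $X$, and by $(*)$ it must also end at $X$. Swapping it changes no parity, preserves $P$, and puts $\gamma$ on a spoke from $u$ to $X$.

Now the $\alpha\gamma$-chains have an even number of ends at $X$ and an odd number at $X'$, hence an odd number at $X_0$. One of them joins $X_0$ to another terminal, which is $X'$ by $(*)$. This chain does not contain $e$. Swapping it gives an equivalent coloring in which $P$ is still a chain, but $\alpha$ and $\beta$ have opposite parities at $X'$. This contradicts $(*)$ and proves the claim.

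Let $F'\supseteq F$ be the class at $X'$ given by the claim. Swapping a chain from Lemma~\ref{lem:chain}(b) shrinks both $F$ and $F'$. Consider the class of $J_{j-2}$ at $X'$ with the same parity as $F'$, which also has size $|F'|$. It cannot be shrunk while $X_1,\ldots,X_{j-2}$ stay balanced, since that would restore the balance at $X'$ after the swap. By induction, the complement $\overline{F'}$ is large, and $J_0\cup\cdots\cup J_{j-2}$ has a cut of size $\Delta-|F'|$ separating $X'$ from $X_0$.

In $J_{j-1}$, the parities of any color at the three terminals add up to the number of vertices modulo two. Therefore $F\cup\overline{F'}$ is a class at $X_0$. Apply Lemma~\ref{lem:chain} to this class, partitioned into $F$ and $\overline{F'}$. In case (b), the two colors of the chain have opposite parities at both $X$ and $X'$. Swapping it gives an equivalent coloring that violates the claim. So (a) holds, and $J_{j-1}$ has a cut of size $|F'|-|F|$ that separates $X_0$ from $X$ and $X'$. Together the two cuts separate $X$ from $X_0$, and they have $\Delta-|F|$ edges.
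\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:plan}]
We balance $X_1,\ldots,X_q$ in turn. Let $a$ and $b$ be the numbers of odd colors at $X_j$ in $J_{j-1}$ and $J_j$. Among the colorings in which $X_1,\ldots,X_{j-1}$ are balanced, choose one minimizing $|a-b|$. Every vertex of $X_j$ has degree $\Delta$ in $G^+$. The spokes at $X_j$ thus come in pairs: two for each bundle edge with its light end in $X_j$, and two for each edge between light vertices of $X_j$. So $a-b$ is even.

Suppose that $a\ne b$. If $a<b$, let $F^-$ be the even class of $J_{j-1}$ and $F^+$ the odd class of $J_j$, both at $X_j$. If $a>b$, take the other two classes. Then $|F^-|+|F^+|\ge\Delta+2$, and shrinking either class would decrease $|a-b|$.

If $F^-$ is large, Lemma~\ref{lem:prefix} gives a cut of size $\Delta-|F^-|\ge\Delta/20$. If $F^+$ is large, Lemmas~\ref{lem:chain} and~\ref{lem:cuts}(ii) give a cut of $J_j$ of size $\Delta-|F^+|\ge\Delta/20$ that separates $X_j$ from its other terminals. At least one of the two classes is large, and the corresponding inequality forces the other to be large too. So both cuts exist. Together they form a cut of $J$ that separates $X_j$ from $X_0$ and has at most $\Delta-2$ edges. This contradicts Lemma~\ref{lem:cuts}(i).
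\end{proof}

\section{The coloring}\label{sec:coloring}

We need two known theorems. The first is Kahn's list edge coloring theorem in its color-degree form.

\begin{theorem}[\cite{kahn}; see also \cite{molloy}]\label{thm:kahn}
For every $\varepsilon>0$ and all sufficiently large $D$, the following holds. Suppose that each edge of a simple graph has a list of at least $(1+\varepsilon)D$ colors, and that at each vertex, each color is in the lists of at most $D$ edges. Then the graph has an edge coloring from the lists.
\end{theorem}

The second is the triangle case of Keevash's theorem on partite decompositions of typical blowups.

\begin{theorem}[\cite{keevash}]\label{thm:keevash}
For every $d>0$ there are $\xi>0$ and an integer $g$ such that the following holds for all sufficiently large $\nu$. Let a tripartite graph have sides $V_1,V_2,V_3$ of sizes between $d\nu$ and $\nu$, with edge density $d_{ij}>d$ between $V_i$ and $V_j$. Suppose that
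\begin{enumerate}
\item[(i)] each vertex has equally many neighbors in the two other sides, and
\item[(ii)] for each $i$, every set $S$ of at most $g$ vertices outside $V_i$ has $(1\pm\xi)|V_i|\prod_{j\ne i}d_{ij}^{|S\cap V_j|}$ common neighbors in $V_i$.
\end{enumerate}
Then the edges of the graph can be partitioned into triangles.
\end{theorem}

Fix $\xi$ and $g\ge4$ for $d=1/400$. They are absolute constants, and so are $\rho=1/300$ and $\lambda=10^{-8}$. We color $G^+$ in three rounds. In the first, we transfer the coloring of $J$ to $G^+$ and prepare some edges for correcting parities.

\begin{lemma}\label{lem:pre}
The boundary edges and the edges at heavy vertices have an edge coloring in which each color is missing at an even number of vertices of each closed part. Moreover, every recorded channel has distinct uncolored edges $e_1,\ldots,e_{\Delta-1}$, called \emph{switches}, for which the colors $c$ and $c+1$ can be \emph{set aside} at both ends of $e_c$, with these properties.
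\begin{enumerate}
\item[(i)] A color set aside at a vertex is neither used there nor set aside there for another switch.
\item[(ii)] At each vertex, $o(\Delta)$ colors are used or set aside, unless the vertex is heavy.
\item[(iii)] In each ball, each color is used or set aside at $O(\Delta^{0.1})$ vertices.
\end{enumerate}
\end{lemma}
\begin{proof}
Assign each link to a cell within distance one of one of its ends. By Proposition~\ref{prop:sparse}, a cell receives $O(\Delta+\Delta^{0.1}\tau)=O(\Delta^{1.05})$ links. Let $\mu(C,c)$ be the number of links of color $c$ assigned to a cell $C$. Among the colorings given by Lemma~\ref{lem:plan}, choose one minimizing $\sum\mu(C,c)^2$.

For each $C$, at least half of the colors $\beta$ have $\mu(C,\beta)\le K\Delta^{0.05}$, for an absolute constant $K$. Suppose that $\mu(C,\alpha)>K\Delta^{0.05}+2$. The ends of these links have spokes to only $O(1)$ terminals. Take a sufficiently large constant number of the links, and one of the colors $\beta$ above that is on spokes at all their ends. Two of the resulting short $\alpha\beta$-chains have the same pair of terminals. Swapping both preserves the parities and decreases the sum, a contradiction. Thus $\mu(C,c)=O(\Delta^{0.05})$ for all $C$ and $c$.

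Give the links these colors in $G^+$, and choose the switches greedily. A recorded channel lies inside one part and avoids $Z$, so none of its edges is a link or is in a bundle. When we choose $e_c$, the colors $c$ and $c+1$ are used or set aside at $O(\Delta^{0.05})$ vertices of the channel. This excludes $O(\Delta^{0.05}\sigma)=o(\Delta)$ edges. Fewer than $\Delta$ of its at least $3\Delta/2$ edges are already switches, so a choice remains.

Finally, treat the bundles one at a time. A bundle with $k\ge4\tau$ edges must receive the $k$ colors of its spokes. At most $2\tau$ colors are used or set aside at each light end. Each color is used or set aside at $O(\Delta^{0.1})$ light ends, because a ball has only that many heavy vertices. The bipartite graph of permitted pairs of edges and colors has minimum degree at least $k/2$, and hence has a perfect matching. We color the bundle accordingly. This gives (i)--(iii).

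A heavy vertex of a closed part $X_i$ now sees every color. The number of vertices of $X_i$ missing $c$ is the number of spokes of color $c$ from light vertices to $X_i$, minus the number from heavy vertices. It is even by Lemma~\ref{lem:plan}.
\end{proof}

For the second round, consider a cell and let $2s$ be the number of its light vertices, so that $\Delta/203\le s\le\Delta$. Divide them into \emph{halves} $A$ and $B$ whose sizes differ by at most one. Put
\[
\pi=(\rho+\zeta)\Delta/s-\kappa,
\]
so that $1/301\le\pi<1$. We make the following independent random choices, in all cells.
\begin{itemize}
\item Each edge between $A$ and $B$ is \emph{reserved} with probability $\pi$. Each edge inside a half is reserved with probability $\kappa$.
\item Each $v\in A\cup B$ \emph{withholds} each color, from all its edges at once, with probability $\rho$. Let $W(v)$ be the set of these colors.
\item Each light vertex of the exterior withholds each color from each of its edges separately, with probability $\rho$.
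\end{itemize}
An uncolored edge is \emph{ordinary} if it is neither reserved nor a switch. Its list consists of the colors not used, set aside, or withheld from it at either end. For each cell, let $\Gamma$ be the tripartite graph on $A$, $B$, and the colors whose edges are the reserved edges between the halves and the pairs $vc$ with $c\in W(v)$.

We require each of the following quantities to be within $\Delta^{2/3}$ of its expectation:
\begin{enumerate}
\item[(R1)] for each uncolored edge, the number of colors withheld from it at neither end;
\item[(R2)] for each light vertex $v$ and color $c$, the number of ordinary edges at $v$ from which $c$ is not withheld, disregarding $W(v)$ if $v$ is in a cell;
\item[(R3)] for each vertex of a half, its number of reserved edges inside that half;
\item[(R4)] in each $\Gamma$, the number of common neighbors in one side of any set of at most $g$ vertices from the other sides.
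\end{enumerate}
We also require that
\begin{enumerate}
\item[(R5)] any two disjoint sets of at least $\lambda\Delta$ light vertices of one cell are joined by at least $\kappa\lambda^2\Delta^2/2$ reserved edges.
\end{enumerate}
Each quantity in (R1)--(R4) is a sum of $O(\Delta)$ independent indicators. By Chernoff's bound, its requirement fails with probability $\exp(-\Omega(\Delta^{1/3}))$. The same bound holds for (R5) in one cell, by Chernoff's bound and a union bound over $2^{O(\Delta)}$ pairs of sets. Each requirement depends only on choices inside a ball, and so shares choices with $\Delta^{O(1)}$ others. By the Lov\'asz local lemma, some outcome satisfies all the requirements. We fix such an outcome.

\begin{lemma}\label{lem:bulk}
The coloring of Lemma~\ref{lem:pre} extends to all edges that are not reserved, so that ordinary edges get colors from their lists and each color is missing at an even number of vertices of each cell.
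\end{lemma}
\begin{proof}
Each list has at least $(1-\rho)^2\Delta-o(\Delta)$ colors. A light vertex of a cell has in expectation at least $(\rho+\zeta-8\eta)\Delta-O(1)$ reserved edges. So each color is in at most $(1-\rho)(1-\rho-\zeta/2)\Delta$ lists at this vertex. A vertex of the exterior is not high, so each color is in at most $(1-\rho)^2(1-\eta)\Delta+o(\Delta)$ lists there. Theorem~\ref{thm:kahn}, with $D=(1-\eta/2)(1-\rho)^2\Delta$ and $\varepsilon=\eta/4$, colors all ordinary edges.

Now take $c=1,\ldots,\Delta-1$ in turn. The switches $e_c$, one from each recorded channel, form a forest on the nodes whose trees correspond to the parts. Call a cell odd if an odd number of its vertices miss $c$. Each closed part has an even number of odd cells, because every edge colored since Lemma~\ref{lem:pre} has both ends in one part. So the forest has a set of edges with odd degree at precisely the odd cells, with no condition at the exterior. Give these switches the color $c$ and the other switches $e_c$ the color $c+1$. This corrects the parity of $c$ in every cell and does not affect the earlier colors.

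The color $\Delta$ needs no correction. Every vertex of a cell has degree $\Delta$, so the total number of colors missing at the vertices of a cell is twice its number of reserved edges.
\end{proof}

Only reserved edges remain. The cells are disjoint, so the last round treats each of them separately.

\begin{lemma}\label{lem:finish}
The coloring of Lemma~\ref{lem:bulk} extends to the reserved edges of every cell.
\end{lemma}
\begin{proof}
Fix a cell. At every moment, let $M_c$ be the set of vertices of $A\cup B$ that miss $c$. Call a pair $(v,c)$ \emph{stray} if initially $v\in M_c$ but $c\notin W(v)$. A withheld color can have been used only in Lemma~\ref{lem:pre} or on a switch, which affects $o(\Delta)$ pairs for each vertex and for each color. A vertex misses as many colors as it has reserved edges, namely at most $(\rho+\zeta)\Delta+o(\Delta)$. Hence each vertex is in at most $2\zeta\Delta$ stray pairs. Call a color \emph{bad} if it is in more than $\sqrt\zeta\Delta$ stray pairs. There are at most $4\sqrt\zeta\Delta$ bad colors.

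First, we make $|M_c\cap A|=|M_c\cap B|$ for every $c$. Both sizes are at least $\rho s-o(\Delta)$. Their difference is even, and is at most $o(\Delta)$ plus the number of stray pairs containing $c$. The differences thus add up to at most $5\zeta\Delta^2$. In each half, protect $\lfloor\rho s-3\lambda\Delta\rfloor$ vertices of $M_c$ that withhold $c$. While the sizes differ, give the color $c$ to an uncolored reserved edge between two unprotected vertices of $M_c$ in the half with more vertices of $M_c$. That half always has at least $3\lambda\Delta-o(\Delta)$ unprotected vertices of $M_c$. Such an edge therefore exists by (R5), since $\zeta\ll\kappa$.

Second, we color the remaining edges inside the halves. The halves now miss equally many colors in total, so they contain equally many uncolored edges, at most $\kappa\Delta^2$ each. Pair those in $A$ with those in $B$. Give each pair in turn a color that is missing at all four ends and has been given to fewer than $\sqrt\kappa\Delta$ pairs. By (R3) and (R4), at least $\rho^4\Delta-O(\kappa\Delta)$ colors satisfy the first condition. At most $\sqrt\kappa\Delta$ colors violate the second, so a choice exists. The equalities $|M_c\cap A|=|M_c\cap B|$ are preserved.

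Third, for each bad color $c$, we give $c$ to a perfect matching of uncolored edges between $M_c\cap A$ and $M_c\cap B$. These matchings use at most $4\sqrt\zeta\Delta$ edges at each vertex. By (R4) and the protection in the first step, the bipartite graph in question has minimum degree at least
\[
\pi\rho s-3\lambda\Delta-O(\sqrt\kappa\Delta)\ge\lambda\Delta.
\]
A violation of Hall's condition would thus give two sets of at least $\lambda\Delta$ vertices, one in each half, with no uncolored edge between them. This is impossible by (R5), since $\sqrt\zeta\ll\kappa$.

Finally, consider the tripartite graph on $A$, $B$, and the colors that are not bad. Its edges are the uncolored edges of the cell and the pairs $vc$ with $v\in M_c$. Each vertex of $A\cup B$ misses as many colors as it has uncolored edges, and each color is missing equally often in the two halves. So condition (i) of Theorem~\ref{thm:keevash} holds. By the bounds above, this graph arises from $\Gamma$ by deleting at most $4\sqrt\zeta\Delta$ colors and changing $O(\sqrt\kappa\Delta)$ adjacencies at each remaining vertex and color. Its densities are therefore within $O(\sqrt\kappa)$ of $\pi$, $\rho$, and $\rho$. By (R4) and Lemma~\ref{lem:cells}, the common neighborhoods in condition (ii) have the required sizes up to $O(\sqrt\kappa\Delta)$. Since $\kappa$ is small in terms of $\xi$ and $g$, the theorem applies with $\nu=\Delta$. For each triangle $uvc$ of the partition, give the edge $uv$ the color $c$. This completes the edge coloring.
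\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
An overfull neighborhood forces $\Delta+1$ colors, and Proposition~\ref{prop:odd} covers odd $\Delta$. Suppose that $\Delta$ is even and sufficiently large, that there is no overfull neighborhood, and that $\chi'(G)>\Delta$. Lemmas~\ref{lem:pre}--\ref{lem:finish} color the edges of $G^+$ with $\Delta$ colors. But $G^+$ contains $H$, and $\chi'(H)>\Delta$, a contradiction.
\end{proof}

\section{The algorithm and concluding remarks}\label{sec:remarks}

The algorithm does not construct any of the objects used in the proof.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute an interval model with sorted endpoints in $O(n+m)$ time~\cite{booth}.

If $\Delta<\Delta_0$, sweep the model from left to right. At each endpoint, store the $\Delta$-edge-colorings of the edges incident to the current clique that extend to all edges incident to the vertices seen so far. There are at most $\Delta_0^2$ edges incident to a clique, so the table has constant size and is updated in constant time.

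If $\Delta\ge\Delta_0$, use Theorem~\ref{thm:structure}. For odd $\Delta$, the answer is $\Delta$. For even $\Delta$, consider each vertex $z$ of degree $\Delta$. The nonadjacent pairs in $N[z]$ correspond to the pairs formed by a right endpoint and a later left endpoint, both inside $I(z)$. One scan of the at most $2\Delta$ endpoints inside $I(z)$ counts them. The answer is $\Delta+1$ if some count is less than $\Delta/2$, and $\Delta$ otherwise. All scans together take $O(m)$ time.
\end{proof}

The constant $\Delta_0$ depends on Theorems~\ref{thm:kahn} and~\ref{thm:keevash} and is enormous. The dynamic programming step is thus of theoretical interest only. It would become unnecessary if Theorem~\ref{thm:structure} held for every $\Delta$, as the conjecture of~\cite{local} predicts. We have not proved this. Note also that Theorem~\ref{thm:main} concerns the value of the chromatic index; we make no claim about the time needed to produce an optimal coloring.

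We used the line in two essential ways. Together with the adjacency lemma, it put every vertex of high degree in a large clique, and it ensured that each segment has at most two closed terminals. Our arguments give neither property for chordal graphs, whose cliques are arranged in a tree. Whether a partition along that tree can replace them is a question we leave open.

\end{document}
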